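\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\wt}{\widetilde}
\newcommand{\ul}{\underline}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sine}{Sine}

\title{Linear pencils and rational functions of random matrices:\\
bulk universality and the threefold way}
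\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a Hermitian block matrix whose blocks are affine functions of finitely many Wigner or rectangular random matrices, and let $J\ge0$ be a constant block matrix. We study the zeros of $\det(H-zJ)$. By linearization, these include the eigenvalues of every self-adjoint matrix-valued polynomial in the random matrices, and of every self-adjoint rational expression with bounded inverses. We prove that at all but finitely many energies, the zeros converge locally to a finite superposition of independent $\Sine_1$, $\Sine_2$ and $\Sine_4$ processes with integer multiplicities. No flatness, irreducibility or symmetry is assumed, and the parameters of the limit are read off from the matrix Dyson equation. Guionnet, Huang and Wang \cite{GHW} recently treated noncomposite scalar polynomials in Wigner matrices, where a single process appears. As an application, we prove bulk universality for the sample canonical correlation coefficients of non-Gaussian data.
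\end{abstract}

\section{Introduction}

Dyson \cite{Dyson} divided Hermitian random matrices into three symmetry classes, indexed by $\beta=1,2,4$. The universality conjecture predicts that, once a matrix has been split into irreducible parts, each part has the local bulk statistics of the Gaussian ensemble of its class. For Wigner matrices this is a theorem; see \cite{EY,LSY,TV}. In multivariate statistics and free probability, however, the matrix of interest is usually a nonlinear function of several random matrices. An example is the sample canonical correlation (SCC) matrix
\begin{equation}\label{scc}
(XX^T)^{-1}XY^T(YY^T)^{-1}YX^T
\end{equation}
of a $p\times n$ matrix $X$ and a $q\times n$ matrix $Y$. Yang \cite{Yang} proved the Tracy--Widom law for \eqref{scc} under a weak tail condition by writing its eigenvalues as the zeros of $\det H(z)$, where $H(z)$ is a self-adjoint block matrix that is linear in $X$ and $Y$. A local law for $H(z)^{-1}$ then controls these zeros, and a continuity argument shows that they are stable under perturbations.

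In this paper we apply this idea to the bulk statistics of arbitrary linear block models, or \emph{pencils}. Linearization has a long history \cite{HT,And13,HMS}, and local laws are known for many such models \cite{And15,AEKN,EF,EKN,Yang}. Bulk universality is known for correlated matrices whose covariance dominates that of a Gaussian ensemble \cite{AEK,EKS}. This flatness condition fails for pencils with zero or repeated blocks. Erd\H os, Kr\"uger and Nemish \cite{EKN} pointed out that this obstructs the usual argument by Dyson Brownian motion, and left universality open. The strongest result we know of is that of Guionnet, Huang and Wang \cite{GHW}. They consider a scalar polynomial in independent Wigner matrices that is not of the form $f(q)$ with $\deg f\ge2$. At all but finitely many bulk energies, they obtain GOE statistics in the real symmetric case and GUE statistics in the complex Hermitian case.

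For a general pencil such a conclusion is false. The spectrum may contain several interleaved families of eigenvalues, each with its own multiplicity and symmetry class, and the decomposition may depend on the energy. We show that nothing else happens: outside a finite set of energies, the limit is a superposition of independent sine processes with $\beta\in\{1,2,4\}$ (Theorem \ref{thm_main}). This covers composite and matrix-valued polynomials, rational functions, rectangular matrices, and mixtures of real and complex matrices. For \eqref{scc} we obtain the $\Sine_1$ limit at every interior point of the limiting spectrum (Corollary \ref{cor_cca}).

The main new step is a normal form. The solution of the Dyson equation splits the pencil into blocks that have no zeros near the given energy, and Hermitian blocks that we call simple. A Frobenius--Schur type indicator gives the index $\beta$ of each simple block. All the coefficients of these blocks depend on the energy, so we must allow a nonlinear spectral parameter, as in \cite{Yang}. To analyze them we use the route taken in \cite{GHW}, from a two-resolvent estimate to eigenvector overlaps and then to microscopic loop equations. Here it is needed for pairs of different pencils and for random observables. The use of two resolvents to bound overlaps goes back to \cite{CES}. That loop equations characterize the sine processes is a theorem of Bourgade and Huang \cite{BH}; we include a proof of the version that we use.

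Section \ref{sec_main} contains the model and the main results, and Section \ref{sec_tools} collects basic tools. In Section \ref{sec_pf1} we reduce Theorem \ref{thm_main} to Theorem \ref{thm_simple} on simple pencils, which is proved in Section \ref{sec_pf2}. The local laws are proved in Section \ref{sec_local}, and the uniqueness for the loop equations in Section \ref{sec_uniq}.

\medskip
\noindent{\bf Conventions.} All limits are taken as $N\to\infty$, with the coefficients of the pencils fixed. The constant $C$ may change from line to line. We write $\xi\prec\zeta$ or $\xi=O_\prec(\zeta)$ if $\mathbb P(|\xi|>N^\varepsilon\zeta)\le N^{-D}$ for all fixed $\varepsilon,D>0$ and large $N$. The operator, Frobenius and $L^p(\mathbb P)$ norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_p$. For a matrix, $\re M=(M+M^*)/2$, $\im M=(M-M^*)/2\ii$ and $M^{-*}=(M^*)^{-1}$.

\section{Definitions and main results}\label{sec_main}

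\subsection{The model}

Each index $a\in\{1,\dots,N\}$ has a \emph{type} $t(a)$ in a fixed finite set. There are $N_t$ indices of type $t$.

\begin{assumption}\label{assm1}
We have $N_t/N=c_t+O(N^{-1/2})$ for constants $c_t>0$. The matrices $X_i=(x^i_{ab})$, $1\le i\le d$, are $N\times N$ Hermitian, and $\overline X_i=\sigma_iX_i$ for fixed signs $\sigma_i=\pm1$. The vectors $x_{ab}=(x^i_{ab})_{i\le d}$, $a\le b$, are independent and centered, with
\[
\E\, x^i_{ab}x^j_{ba}=\delta_{ij}/N\quad(a\ne b),\qquad \E|\sqrt N x^i_{ab}|^p\le C_p\quad(p\ge1).
\]
\end{assumption}

The $X_i$ need not be independent of each other. If $\sigma_1=1$ and $\sigma_2=-1$, then $(X_1+X_2)/\sqrt2$ represents a complex Wigner matrix, and $(X_1+\ii X_2)/\sqrt2$ a real matrix with i.i.d.\ entries. Rectangular matrices appear as off-diagonal blocks. It is standard that $\|X_i\|\prec1$, and that $\|X_i\|\le C$ with probability $1-o(1)$.

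A \emph{graded space} is a space $\bigoplus_t\C^{k_t}$, with coordinate projections $P_t$. A subspace or a linear map is \emph{graded} if it respects this decomposition. A \emph{pencil} $L=(K_0;K_1,\dots,K_d)$ is a tuple of Hermitian matrices on a graded space, with $K_0$ graded. For $e=(i,t,t')$, put
\[
K_e=P_tK_iP_{t'},\qquad \bar e=(i,t',t),\qquad c_e=c_{t'},\qquad\sigma_e=\sigma_i,
\]
and let $X_e$ be the $N_t\times N_{t'}$ block of $X_i$. Then
\begin{equation}\label{defH}
H=L(X):=K_0+\sum_eK_e\otimes X_e
\end{equation}
is a Hermitian matrix on $\bigoplus_t\C^{k_t}\otimes\C^{N_t}$, where graded matrices act on the first factors. The conjugate pencil $\overline L=(\overline K_0;\sigma_i\overline K_i)$ satisfies $\overline L(X)=\overline{L(X)}$.

\begin{assumption}\label{assm2}
$J\ge0$ is a graded matrix, and $\|(H-\ii J)^{-1}\|\le C$ with probability $1-o(1)$.
\end{assumption}

This is automatic if $J>0$. When $H-\ii J$ is invertible, the zeros of $\det(H-zJ)$ are real, since $(H-zJ)v=0$ with $z\notin\R$ forces $Jv=0$. We denote them by $\lambda_\alpha$, with multiplicity.

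\subsection{Bulk universality}

For $\beta=1,2,4$, let $\Sine_\beta(\rho)$ be the limiting eigenvalue process of the GOE, GUE or GSE at the center of the spectrum, scaled to have intensity $\rho$. Kramers pairs are counted once, and $\Sine_\beta(0)$ is empty. Point processes carry the vague topology.

\begin{theorem}\label{thm_main}
Suppose Assumptions \ref{assm1} and \ref{assm2} hold. There is a finite set $\mathcal E\subset\R$, depending only on $L$, $J$, $(c_t)$ and $(\sigma_i)$, such that for every $E\in\R\setminus\mathcal E$,
\begin{equation}\label{mainlimit}
\sum_\alpha\delta_{N(\lambda_\alpha-E)}\ \Longrightarrow\ \sum_{j=1}^r m_j\,\xi_j
\end{equation}
in distribution. Here $r\ge0$, the $m_j$ are positive integers, and the $\xi_j$ are independent $\Sine_{\beta_j}(\rho_j)$ processes with $\beta_j\in\{1,2,4\}$. These parameters do not depend on the laws of the entries. Moreover, $\sum_jm_j\rho_j=\rho(E)$, where $\rho$ is the density on $\R\setminus\mathcal E$ of the limit of $N^{-1}\sum_\alpha\delta_{\lambda_\alpha}$.
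\end{theorem}

\begin{corollary}\label{cor_rat}
Let $\mathcal R$ be a Hermitian matrix obtained from the blocks $X_e$ and constants by a fixed sequence of sums, products, inverses and formations of block matrices. Suppose Assumption \ref{assm1} holds, and that the inverses that occur are bounded by a constant with probability $1-o(1)$. Then the conclusion of Theorem \ref{thm_main} holds for the eigenvalues of $\mathcal R$. In particular, it holds for every self-adjoint matrix-valued polynomial.
\end{corollary}

\begin{proof}
The usual linearization algorithm \cite{HMS} gives $\mathcal R=u^*Q^{-1}v$ with constant graded maps $u,v$ and a non-Hermitian matrix $Q$ of the form \eqref{defH}. For a variable, a sum, a product and an inverse, one takes respectively
\[
\begin{pmatrix}1&-X_e\\0&1\end{pmatrix},\quad Q_1\oplus Q_2,\quad\begin{pmatrix}Q_1&-v_1u_2^*\\0&Q_2\end{pmatrix},\quad\begin{pmatrix}0&u_1^*\\v_1&Q_1\end{pmatrix}.
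\]
By induction, $\|Q^{-1}\|\le C$ with probability $1-o(1)$. Let
\[
H=\begin{pmatrix}0&u^*&v^*\\u&0&-2Q^*\\v&-2Q&0\end{pmatrix},\qquad J=\diag(1,0,0).
\]
The Schur complement of the lower right $2\times2$ block in $H-zJ$ is $\mathcal R-z$. Hence Assumption \ref{assm2} holds, and the $\lambda_\alpha$ are the eigenvalues of $\mathcal R$.
\end{proof}

\begin{remark}
Every feature of \eqref{mainlimit} is needed. Direct sums of copies of Gaussian ensembles realize all values of the parameters. The exceptional set can be nonempty: the spectrum of an imaginary antisymmetric Wigner matrix is exactly symmetric about $E=0$. We do not determine the statistics at the exceptional energies, and we do not give a rate of convergence.
\end{remark}

\subsection{Simple pencils and local laws}

For pencils $L,L'$ and graded maps $R$, define
\[
\av R=\sum_tc_t\tr(P_tR),\qquad S_{LL'}[R]=\sum_ec_eK_eRK'_{\bar e},\qquad S=S_{LL}.
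\]

\begin{definition}\label{def_simple}
A \emph{solved pencil} $(L,M)$ is a pencil together with a graded solution of the Dyson equation
\begin{equation}\label{dyson}
M^{-1}=K_0-S[M],\qquad \Gamma:=\im M\ge0 .
\end{equation}
Its conjugate is $(\overline L,M^T)$. It is \emph{congruent} to $(O^*LO,O^{-1}MO^{-*})$ for every invertible graded $O$. We call it
\begin{itemize}
\item \emph{stable} if $1-MS[\cdot]M$ is invertible on graded matrices;
\item \emph{regular} if it is stable and $1-MS_{L\overline L}[\cdot]M^T$ is also invertible;
\item \emph{simple} if $\Gamma>0$ and the matrices $A_e:=MK_e$ have no common nontrivial graded invariant subspace.
\end{itemize}
A stable simple pencil has index $\beta=2$ if it is not congruent to its conjugate. Otherwise the congruence satisfies $O\overline O=1$ or $O\overline O=-1$ (Lemma \ref{lem_struct}), and we set $\beta=1$ or $\beta=4$, respectively. We put $\nu=2$ if $\beta=4$, and $\nu=1$ otherwise.
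\end{definition}

For a pencil $B=(B_0;B_i)$ on the same space as $L$, let
\begin{equation}\label{defell}
\ell(B)=\im\mathfrak a_M(B),\qquad \mathfrak a_M(B)=\av{MB_0}-\sum_ec_e\av{MB_eMK_{\bar e}} .
\end{equation}
Note that $\overline{\mathfrak a_M(B)}=\mathfrak a_{M^*}(B)$.

\begin{theorem}\label{thm_simple}
Suppose Assumption \ref{assm1} holds. Let $L_1(z),\dots,L_r(z)$ be pencils that are real analytic in $z$ near $E\in\R$, continued to complex $z$. Suppose that $(L_j(E),M_j)$ are simple, that their direct sum is regular, and that none is congruent to another one or to the conjugate of another one. Then the processes
\[
\sum_{z:\ \det L_j(z)(X)=0}\delta_{N(z-E)},\qquad 1\le j\le r,
\]
converge jointly in distribution to $\nu_j\xi_j$. Here the $\xi_j$ are independent $\Sine_{\beta_j}(\rho_j)$ processes, and $\rho_j=|\ell_j(\partial_zL_j(E))|/(\pi\nu_j)$.
\end{theorem}

\begin{corollary}\label{cor_cca}
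Let the entries of $X$ and $Y$ in \eqref{scc} be independent real variables with mean zero, variance one and uniformly bounded moments of each order. Suppose $p/n=a+O(n^{-1/2})$ and $q/n=b+O(n^{-1/2})$, where $a,b>0$ and $a+b<1$. Put $\lambda_\pm=(\sqrt{a(1-b)}\pm\sqrt{b(1-a)})^2$. For every $E\in(\lambda_-,\lambda_+)$, the eigenvalues of \eqref{scc} satisfy
\[
\sum_\alpha\delta_{n(\lambda_\alpha-E)}\Longrightarrow\Sine_1\Big(\frac{\Delta}{2\pi E(1-E)}\Big),\qquad\Delta=\sqrt{(\lambda_+-E)(E-\lambda_-)} .
\]
\end{corollary}

\begin{proof}
We use the linearization of \cite{Yang}. Take three types of sizes $p,q,n$, with $(k_t)=(1,1,2)$, and
\[
K_0=\begin{pmatrix}0&0\\0&D(z)\end{pmatrix},\quad K_1=c_3^{-1/2}\begin{pmatrix}0&I_2\\I_2&0\end{pmatrix},\quad D(z)=\frac1{z-1}\begin{pmatrix}1&-z^{-1/2}\\-z^{-1/2}&1\end{pmatrix}.
\]
The $(1,3)$ and $(2,3)$ blocks of the real Wigner matrix $X_1$ are $X/\sqrt N$ and $Y/\sqrt N$. With probability $1-o(1)$, both $XX^T$ and $YY^T$ are invertible. By Schur complements, the zeros of $\det L(z)(X_1)$ near $E$ are then the eigenvalues of \eqref{scc} near $E$. As computed in \cite{Yang}, equation \eqref{dyson} is solved by $M=(-1/\varpi_{11})\oplus(-1/\varpi_{22})\oplus\varpi$, where
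\[
\varpi=\frac{1-a-b+\ii\Delta}2\begin{pmatrix}1&\sqrt E\\\sqrt E&1\end{pmatrix}+\frac{E-1}2\begin{pmatrix}1-2a&-\sqrt E\\-\sqrt E&1-2b\end{pmatrix}.
\]
Clearly $\Gamma>0$. If $L(E)U=ZL(E)$ with $U,Z$ graded, then the coefficient $K_1$ gives $U_3=\diag(Z_1,Z_2)$ and $Z_3=\diag(U_1,U_2)$. Since no entry of $D(E)$ vanishes, $U=Z$ is scalar. By Lemma \ref{lem_struct}(v), $(L(E),M)$ is simple and stable. It equals its conjugate, so it is regular and $\beta=1$. Finally, $\tr(D'(E)\im\varpi)=\Delta/(2E(E-1))$, and Theorem \ref{thm_simple} applies.
\end{proof}

For $\eta>0$, equation \eqref{dyson} with $K_0-\ii\eta$ in place of $K_0$ has a unique solution with positive definite imaginary part \cite{HRS}. We say that $M$ is \emph{attained} if this solution tends to $M$ as $\eta\downarrow0$. By the implicit function theorem, this holds whenever $(L,M)$ is stable and $\Gamma>0$.

We view large matrices as $N\times N$ arrays of blocks of size $k_{t(a)}\times k_{t(b)}$, and write
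\[
\ul U=\frac1N\sum_ac_{t(a)}^{-1}U_{aa},\qquad G(z)=(H-z)^{-1},\qquad g=\ul G .
\]
Thus $\ul U$ is graded and $\av{\ul U}=N^{-1}\tr U$. Put $n_*=N^{1/8}$ and $\eta_*=n_*/N$. Let $\Pi$ be the spectral projection of $H$ onto $[-\eta_*,\eta_*]$.

\begin{theorem}[Local laws]\label{thm_local}
Suppose Assumption \ref{assm1} holds, $(L,M)$ is stable, and $M$ is attained.
\begin{itemize}
\item[(1)] For fixed $\varepsilon>0$ and $N^{-1+\varepsilon}\le\eta\le1$, we have $\max_{a,b}\|G_{ab}(\ii\eta)-\delta_{ab}P_{t(a)}M\|\prec(N\eta)^{-1/2}+\eta$.
\item[(2)] $\E\|g(\ii\eta_*)-M\|^2\prec(\|\Gamma\|+n_*^{-1/2})\,n_*^{-2}$.
\item[(3)] If $(L,M)$ is simple and $B$ is a pencil with $\ell(B)=0$, then $\E\|\Pi B(X)\Pi\|_F^2\prec n_*^{-1/4}$.
\item[(4)] If $(L,M)$ and $(L',M')$ are simple and not congruent, and their direct sum is stable, then $\E\|\Pi B_0\Pi'\|_F^2\prec n_*^{-1/4}$ for every fixed graded map $B_0$.
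\end{itemize}
\end{theorem}

Part (1) is of the standard kind \cite{AEKN,EKN}. We include its short proof because our blocks are rectangular.

\section{Basic notations and tools}\label{sec_tools}

For a solved pencil, $M^*$ also solves the first equation in \eqref{dyson}, and
\begin{equation}\label{ward}
\im M^{-1}=-S[\Gamma],\qquad\Gamma=MS[\Gamma]M^*=M^*S[\Gamma]M,\qquad MK_0=1+\sum_ec_eA_eA_{\bar e}.
\end{equation}
So every coefficient of $ML$ is a polynomial in the $A_e$. We will use three elementary facts.
\begin{itemize}
\item[(F1)] The map $S_{LL'}$ is self-adjoint for the inner product $\av{R_1^*R_2}$. Hence, for invertible graded $M,M'$, the kernels of $1-MS_{LL'}[\cdot]M'$, of $1-M^*S_{LL'}[\cdot]M'^*$ and of $1-M'S_{L'L}[\cdot]M$ have the same dimension. In particular, the direct sum of a regular pencil and its conjugate is stable.
\item[(F2)] The maps $MS[\cdot]M$ and $MS_{L\overline L}[\cdot]M^T$ are similar to
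\[
R\mapsto\sum_ec_eA_eRA_{\bar e}\qquad\text{and}\qquad R\mapsto\sum_ec_e\sigma_eA_eRA_e^T .
\]
Hence stability and regularity are preserved by congruence, and pass to the diagonal blocks when the $A_e$ are block triangular.
\item[(F3)] Let $\varrho(A)$ be the spectral radius of $\Phi_A:R\mapsto\sum_ec_eA_eRA_e^*$. By the Cauchy--Schwarz inequality, $R\mapsto\sum_ec_eA_eRA_e'^*$ has spectral radius at most $\sqrt{\varrho(A)\varrho(A')}$. The tuple $(A_{\bar e}^*)_e$ gives the adjoint of $\Phi_A$, so it has the same radius as $A$.
\end{itemize}

The next lemma is a known Perron--Frobenius argument for completely positive maps; see \cite{EH,FNW}.

\begin{lemma}\label{lem_PF}
Let $A$ and $A'$ be tuples without nontrivial graded invariant subspaces. Suppose $\Phi_A$ and $\Phi_{A'}$ fix graded matrices $\Gamma>0$ and $\Gamma'>0$. If $R\ne0$ is graded and $R=\sum_ec_eA_eRA_e'^*$, then $U=R\Gamma'^{-1}$ is invertible and $A_eU=UA_e'$ for all $e$.
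\end{lemma}

\begin{proof}
After a change of bases, $\Gamma=1$, $\Gamma'=1$ and $\|R\|=1$. Let $V=\{v:\|Rv\|=\|v\|\}$, a nonzero graded subspace. For $v\in V$,
\[
\|v\|^2=\sum_ec_e(A_e^*Rv)^*RA_e'^*v\le\Big(\sum_ec_e\|A_e^*Rv\|^2\Big)^{1/2}\Big(\sum_ec_e\|A_e'^*v\|^2\Big)^{1/2}=\|v\|^2 .
\]
Equality forces $A_e'^*v\in V$ and $RA_e'^*v=A_e^*Rv$. So $V$ is the whole space, and the range of $R$ is invariant under the $A_e^*$. Thus $R$ is unitary and $A_eR=RA'_e$.
\end{proof}

\begin{lemma}\label{lem_struct}
Let $(L,M)$ be a solved pencil with $\Gamma>0$. In (i)--(iv), assume that it is stable.
\begin{itemize}
\item[(i)] If $LU=ZL$ with $U,Z$ graded, then $UM=MZ$, and $U$ commutes with every $A_e$.
\item[(ii)] $(L,M)$ is congruent to a direct sum of simple pencils.
\item[(iii)] Let $(L,M)$ and $(L',M')$ be simple and stable. The kernel of $1-MS[\cdot]M^*$ is $\C\Gamma$. The kernel of $1-MS_{LL'}[\cdot]M'^*$ is nonzero if and only if the two pencils are congruent.
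\item[(iv)] If $(L,M)$ is simple and congruent to its conjugate by $O$, then $O\overline O=\pm1$, and the sign does not depend on $O$. After a congruence, $O$ is unitary.
\item[(v)] If $LU=ZL$ with $U,Z$ graded implies that $U=Z$ is scalar, then $(L,M)$ is simple and stable.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $R=UM-MZ$, we have $M^{-1}RM^{-1}=ZS[M]-S[M]U=S[R]$. So $R=0$, and $UA_e=MZK_e=A_eU$.

(ii) Let $V$ be a nontrivial graded invariant subspace. By \eqref{ward}, the coefficients of $L$ map $V$ into $M^{-1}V$. Since $\im M^{-1}<0$, the space $(M^{-1}V)^\perp$ is a complement of $V$. In a basis adapted to these two spaces, the Hermitian pencil $L$ is block diagonal. By (i), so is $M$. Now use induction.

(iii) The first claim follows from Lemma \ref{lem_PF} and Schur's lemma, and it gives the ``if'' part of the second. Conversely, a nonzero kernel gives an invertible $U$ with $A_eU=UA'_e$. By \eqref{ward}, $MLU=UM'L'$. Hence $U^*LU=ZL'$ with $Z=U^*M^{-1}UM'$. The left side is Hermitian, so $L'Z^*=ZL'$. By (i) and Schur's lemma, $Z$ is a real scalar. Taking imaginary parts in $U^*M^{-1}U=ZM'^{-1}$ gives $Z>0$, and $Z^{-1/2}U$ is a congruence.

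(iv) A congruence of $(L,M)$ with itself commutes with the $A_e$, so it is a scalar of modulus one. Thus $O$ is unique up to a phase, and $O\overline O=\theta$ with $|\theta|=1$. Since $\theta O=O\overline OO=\overline\theta O$, we get $\theta=\pm1$. Average the inner product over the antilinear map $v\mapsto O\overline v$, and pass to a graded orthonormal basis. This makes $O$ unitary.

(v) The splitting of $L$ in (ii) did not use stability, and it produces a nonscalar $U$. So $(L,M)$ is simple. The tuple $M^*K_e=(M^{-1}A_{\bar e}M)^*$ then has no nontrivial graded invariant subspace either. If stability fails, Lemma \ref{lem_PF} gives an invertible $U$ with $MLU=UM^*L$. Then $U=M^{-1}UM^*$ is scalar, so $M=M^*$, a contradiction.
\end{proof}

\begin{lemma}\label{lem_free}
Under Assumptions \ref{assm1} and \ref{assm2}, there is an analytic solution of $M(z)^{-1}=K_0-zJ-S[M(z)]$ on the upper half-plane $\C_+$, with $\im M(z)\ge0$ and the following properties.
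\begin{itemize}
\item[(i)] $N^{-1}\sum_\alpha(\lambda_\alpha-z)^{-1}\to\av{JM(z)}$ in probability.
\item[(ii)] With $\Phi_z=M(z)S[\cdot]M(z)^*$, we have for bounded $z\in\C_+$
\begin{equation}\label{series}
\sum_{l\ge0}\Phi_z^l[M(z)M(z)^*]\le C\Big(1+\frac{\im M(z)}{\im z}\Big).
\end{equation}
\item[(iii)] The two operators in Definition \ref{def_simple} are invertible at $M(z)$ for $z\in\C_+$, and $M$ is an algebraic function. For all but finitely many $E\in\R$, it extends analytically to $E$ and $(L-EJ,M(E))$ is regular.
\end{itemize}
\end{lemma}

\begin{proof}
By the usual count of noncrossing pairings, the $X_i$ and the projections onto the types converge in moments, in probability, to a free semicircular family and projections free from it. Let $h$ be the corresponding limit of $H$, in a $C^*$-algebra with a faithful trace, and let $\mathsf E$ be the limit of the map $U\mapsto\ul U$. Then $h-K_0$ is an operator-valued semicircular element with covariance $S$; see \cite{MS}.

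Convergence of moments and Assumption \ref{assm2} show that $h-\ii J$ is invertible. Let $z\in\C_+$ and let $v$ be a unit vector. If $(h-zJ)v$ is small, then so is $J^{1/2}v$, and hence so is $(h-\ii J)v$. The same applies to the adjoint, so $\mathcal G=(h-zJ)^{-1}$ exists. Put $M(z)=\mathsf E\mathcal G$. The same argument bounds $(H-zJ)^{-1}$, and (i) follows by polynomial approximation from $\sum_\alpha(\lambda_\alpha-z)^{-1}=\tr J(H-zJ)^{-1}$.

The Schwinger--Dyson equations of a semicircular element give the Dyson equation and
\[
\mathsf E[\mathcal G\mathcal G^*]=MM^*+\Phi_z\big[\mathsf E[\mathcal G\mathcal G^*]\big].
\]
Indeed, these identities hold by power series when the resolvents have large graded spectral parameters, and extend by analyticity in each parameter. Iterating, the left side of \eqref{series} is at most $\mathsf E[\mathcal G\mathcal G^*]$. Now (ii) follows from $\mathcal G(z)=\mathcal G(\ii)+(z-\ii)\mathcal G(z)J\mathcal G(\ii)$ and $\mathcal GJ\mathcal G^*=\im\mathcal G/\im z$.

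By (ii), $\Phi_z$ has spectral radius less than one. By (F2) and (F3), both operators are invertible. So $M(z)$ is a nondegenerate solution of a polynomial system, and is therefore algebraic. The determinants of the two operators are nonzero algebraic functions, which proves (iii).
\end{proof}

Finally we record the integration by parts formula. Write $W=H-K_0$. Let $\wt X$ be an independent Gaussian family with
\[
\wt\E\,\wt x^i_{ab}\wt x^j_{a'b'}=N^{-1}\delta_{ij}(\delta_{ab'}\delta_{ba'}+\sigma_i\delta_{aa'}\delta_{bb'}).
\]
Let $\wt W$ be built from $\wt X$, and let $\wt\partial$ be the derivative in the direction $\wt X$.

\begin{lemma}\label{lem_ibp}
Let $f(X)$ be a smooth matrix function whose derivatives of order at most two are polynomially bounded in $N$ and $X$. Suppose that $f_{ba}$ and its first two derivatives in $x_{ab}$ are $O_\prec(\Xi)$, where $\Xi\ge1$ is deterministic, uniformly when $x_{ab}$ is multiplied by a number in $[0,1]$. Then
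\begin{equation}\label{ibp}
\E\,\ul{Wf}=\E\wt\E\,\ul{\wt W\wt\partial f}+O_\prec(N^{-1/2}\Xi).
\end{equation}
Moreover, for matrices $U,V$ independent of $\wt X$,
\begin{equation}\label{contract}
\wt\E\,\ul{\wt WU\wt W'V}=S_{LL'}[\ul U]\,\ul V+O(N^{-2}\|U\|_F\|V\|_F).
\end{equation}
\end{lemma}

\begin{proof}
Expand $f_{ba}$ in $x_{ab}$ about zero. The error in $\E x^i_{ab}f_{ba}$ is $O_\prec(N^{-3/2}\Xi)$ for $a\ne b$, and $O_\prec(N^{-1}\Xi)$ for $a=b$. Summing gives \eqref{ibp}. The two terms in \eqref{contract} come from the two terms in the covariance.
\end{proof}

If the entries of a resolvent are $O_\prec(1)$, they remain so when $x_{ab}$ is rescaled, by the Woodbury formula. This gives the required uniformity in all our applications.

\section{Proof of Theorem \ref{thm_main}}\label{sec_pf1}

In this section we assume Theorems \ref{thm_simple} and \ref{thm_local}. Fix $E$ outside the finite set of Lemma \ref{lem_free}(iii). Write $L_E=L-EJ$ and $M=M(E)$, and let $V=\operatorname{ran}\Gamma$.

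\begin{lemma}[Normal form]\label{lem_normal}
After a congruence, $M^{-1}$ and all the coefficients of $L_E$ have the block pattern
\begin{equation}\label{pattern}
\begin{pmatrix}0&0&0&*\\0&*&0&*\\0&0&*&*\\ *&*&*&*\end{pmatrix}.
\end{equation}
Blocks $1$ and $2$ span $V$, and blocks $1$ and $4$ have the same graded dimension. The rows and columns $1$ and $3$ of $\im M^{-1}$ vanish. The pair $\big((L_E)_{22},((M^{-1})_{22})^{-1}\big)$ is a regular direct sum of simple pencils. Some blocks may be empty.
\end{lemma}

\begin{proof}
Let $V_0=\ker S[\Gamma]$. By \eqref{ward}, $M^{-1}=M^{-*}$ on $V_0$, and $M^{-1}V_0=V^\perp$. In particular, $V$ and $V_0$ have complementary graded dimensions. For $v\in V_0$, the identity $v^*S[\Gamma]v=0$ gives $\Gamma K_ev=0$, so $K_eV_0\subset V^\perp$. It follows that $K_0-EJ=M^{-1}+\sum_ec_eK_eMK_{\bar e}$ also maps $V_0$ into $V^\perp$.

Choose graded bases of $V\cap V_0$, of a complement of it in $V$, of a complement of it in $V_0$, and of a complement of $V+V_0$. This gives \eqref{pattern}, together with the claims on the dimensions and on $\im M^{-1}$.

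Exchanging rows $1$ and $4$ makes \eqref{pattern} upper triangular. So for any $B$ with this pattern, $MB$ is block upper triangular, with diagonal blocks
\begin{equation}\label{diagblocks}
((M^{-1})_{41})^{-1}B_{41},\quad((M^{-1})_{22})^{-1}B_{22},\quad((M^{-1})_{33})^{-1}B_{33},\quad((M^{-1})_{14})^{-1}B_{14}.
\end{equation}
The second diagonal block of the last identity in \eqref{ward} is the Dyson equation for $(L_E)_{22}$. Its solution has positive definite imaginary part, because $\im(M^{-1})_{22}=-S[\Gamma]_{22}<0$. It is regular by (F2). Now apply Lemma \ref{lem_struct}(ii).
\end{proof}

\begin{lemma}\label{lem_trans}
With probability $1-o(1)$, the matrices $(L_E)_{33}(X)$, $(L_E)_{14}(X)$ and $(L_E)_{41}(X)$ have inverses of norm at most $C/\eta_*$.
\end{lemma}

\begin{proof}
For $v\perp V$ we have $v^*\im M(E+\ii\eta)v=O(\eta)$. Letting $\eta\downarrow0$ in \eqref{series} gives $\sum_lv^*\Phi_E^l[MM^*]v<\infty$. Since $MM^*>0$, the tuple $\widehat A$ induced by $A$ on the quotient by $V$ satisfies $\varrho(\widehat A)<1$.

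On this quotient, $ML_E(X)$ induces $T(X)=T_0+\sum_e\widehat A_e\otimes X_e$, with $T_0=1+\sum_ec_e\widehat A_e\widehat A_{\bar e}$. Its Hermitization is a solved pencil, with
\[
K_0^\circ=\begin{pmatrix}0&T_0^*\\T_0&0\end{pmatrix},\qquad K_e^\circ=\begin{pmatrix}0&\widehat A_{\bar e}^*\\\widehat A_e&0\end{pmatrix},\qquad M^\circ=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
We have $M^\circ K^\circ_e=\widehat A_e\oplus\widehat A_{\bar e}^*$. By (F3), the positive map $\Phi^\circ=M^\circ S^\circ[\cdot]M^\circ$ has spectral radius less than one, so this pencil is stable. The solution near $M^\circ$ of the Dyson equation with $K_0^\circ-\ii\eta$ equals $M^\circ+\ii\eta(1-\Phi^\circ)^{-1}[1]+O(\eta^2)$. Its imaginary part is positive definite for small $\eta$, so $M^\circ$ is attained.

A singular value of $T(X)$ in $[0,\eta_*]$ would give $\av{\im g^\circ(\ii\eta_*)}\ge1/(2n_*)$. By Theorem \ref{thm_local}(2) with $\Gamma^\circ=0$, this has probability $O_\prec(n_*^{-1/2})$. The matrix $T(X)$ is block triangular, and by \eqref{diagblocks} its diagonal blocks are $(L_E)_{33}(X)$ and $(L_E)_{14}(X)$, up to constant invertible factors. Finally, $(L_E)_{41}(X)=(L_E)_{14}(X)^*$.
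\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Group the simple summands of Lemma \ref{lem_normal} up to congruence and conjugation. We can choose the congruence $O$ so that the second block is a direct sum of $n_j$ copies of $L_j$ or $\overline L_j$, $1\le j\le r$, where the $L_j$ satisfy the hypotheses of Theorem \ref{thm_simple} at $E$.

We now let $E$ vary. The function $E\mapsto M(E)$ is semialgebraic by Lemma \ref{lem_free}(iii). There are finitely many choices of the discrete data, that is, the block dimensions and the arrangement of the copies. For each choice, the pairs $(E,O)$ with the above properties form a semialgebraic set, by the Tarski--Seidenberg theorem. By semialgebraic choice, we may take $O$ and the discrete data to be semialgebraic functions of $E$. Such functions are real analytic outside a finite set \cite{BCR}. We let $\mathcal E$ be the union of this set and that of Lemma \ref{lem_free}(iii).

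Fix $E\notin\mathcal E$, and put $\mathcal L(z)=O(z)^*(L-zJ)O(z)$ for real $z$ near $E$. Since $\det\overline L_j(X)=\det L_j(X)$, we have, up to a nonvanishing deterministic analytic factor,
\begin{equation}\label{factor}
\det(H-zJ)=\det\mathcal L_{41}(z)(X)\,\det\mathcal L_{33}(z)(X)\,\det\mathcal L_{14}(z)(X)\prod_{j=1}^r\big(\det L_j(z)(X)\big)^{n_j}.
\end{equation}
This identity continues analytically to complex $z$ near $E$. For $|z-E|=O(N^{-1})$, the first three matrices are within $O_\prec(N^{-1})$ of their values at $E$. By Lemma \ref{lem_trans}, they contribute no zeros with probability $1-o(1)$. Theorem \ref{thm_simple} now gives \eqref{mainlimit}, with $m_j=n_j\nu_j$.

It remains to compute $\wt\rho(E)=\sum_jm_j\rho_j$, which is continuous on $\R\setminus\mathcal E$. By Lemma \ref{lem_free}(i), $\rho(E)=\av{J\Gamma}/\pi$. Integrate the expected number of zeros in $(E,E+1/N)$ over $E$ in a compact interval disjoint from $\mathcal E$, working on the event of Assumption \ref{assm2}. Fatou's lemma gives $\int\wt\rho\le\int\rho$, so $\wt\rho\le\rho$.

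For the converse, \eqref{dyson} gives $\mathfrak a_M(L_E\Omega+\Omega^*L_E)=\av{\Omega+\Omega^*}\in\R$ for every graded $\Omega$. Since $\ell$ is invariant under constant congruences, it follows that
\[
\ell(\partial_z\mathcal L(E))=\ell(-J)=-\pi\rho(E).
\]
The pencil $\partial_z\mathcal L(E)$ has the pattern \eqref{pattern}. Hence $\mathfrak a_M(\partial_z\mathcal L(E))$ is a sum of four contributions from the diagonal blocks \eqref{diagblocks}. Only the second changes when $M$ is replaced by $M^*$, because the rows and columns $1$ and $3$ of $\im M^{-1}$ vanish. Also, $\ell$ is invariant under conjugation. Thus $-\pi\rho(E)=\sum_jn_j\ell_j(\partial_zL_j(E))$, which gives $\rho\le\wt\rho$.
\end{proof}

\begin{remark}
If $H$ is built from complex Wigner matrices only, then $S_{L_j\overline L_j}=0$ for every $j$. By Lemma \ref{lem_struct}(iii), all the $\beta_j$ then equal $2$.
\end{remark}

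\section{Proof of Theorem \ref{thm_simple}}\label{sec_pf2}

\subsection{The loop equations}

Let $s$ be a Nevanlinna function whose measure is a locally finite counting measure. It extends meromorphically to $\C$, with $s(\overline\zeta)=\overline{s(\zeta)}$, and $s=-\chi'/\chi$ for a real entire function $\chi$. Put $\Theta=\chi(\ii)/\chi(-\ii)$, so that $|\Theta|=1$. A \emph{test function} is a product $F=\Theta^Q\prod_ls(w_l)$, with $Q\in\mathbb Z$ and finitely many $w_l\notin\R$.

Write $s[\zeta,w]=(s(\zeta)-s(w))/(\zeta-w)$. Let $\nabla_\zeta$ be the derivation determined by $\nabla_\zeta\log\chi(w)=-s[\zeta,w]$, that is,
\[
\nabla_\zeta s(w)=\partial_ws[\zeta,w],\qquad\nabla_\zeta\Theta=-\Theta\,\big(s[\zeta,\ii]-s[\zeta,-\ii]\big).
\]
For finitely many points $x$, this is $\nabla_\zeta=-\sum_x(x-\zeta)^{-1}\partial_x$. The loop equations for a random $s$ are
\begin{equation}\label{loop}
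\E\Big[\Big(s(\zeta)^2+1+\Big(\frac2\beta-1\Big)s'(\zeta)\Big)F+\frac2\beta\nabla_\zeta F\Big]=0,\qquad\zeta\notin\R .
\end{equation}
The following form of the theorem of Bourgade and Huang \cite{BH} is proved in Section \ref{sec_uniq}.

\begin{proposition}\label{prop_uniq}
Let $\beta\in\{1,2,4\}$. There is at most one law of $s$ that satisfies \eqref{loop} for all test functions and, for some constant $C$,
\begin{equation}\label{subg}
\|s(\zeta)-\ii\|_p\le C\sqrt p/\im\zeta\qquad(\zeta\in\C_+,\ p\ge1).
\end{equation}
\end{proposition}

Fix $j$ and write $(L,M)=(L_j(E),M_j)$. Let $\theta=1,0,-1$ for $\beta=1,2,4$, so that
\begin{equation}\label{constants}
\theta/\nu=2/\beta-1,\qquad(1+|\theta|)/\nu^2=2/\beta .
\end{equation}
After a constant congruence of the family $L_j(z)$, we may assume that $\av\Gamma=\nu$ and, if $\theta\ne0$, that $\overline L=O^*LO$ with $O$ unitary. In that case $\mathcal T\psi=O\overline\psi$ is antiunitary, commutes with $H=L(X)$, and satisfies $\mathcal T^2=\theta$. For $\beta=4$, the eigenvalues therefore come in equal pairs.

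Let $x_\alpha/N$ be the eigenvalues of $H$, with orthonormal eigenvectors $\psi_\alpha$. Define
\[
s_N(\zeta)=s_N^{(j)}(\zeta)=\frac1\nu\Big(\sum_\alpha\frac1{x_\alpha-\zeta}-\re\av M\Big).
\]

\begin{lemma}\label{lem_loop}
For $s=s_N^{(j)}$, the left side of \eqref{loop} tends to zero. This remains true if the integrand is multiplied by a fixed product of values $s_N^{(l)}(w)$, with $l\ne j$ and $w\notin\R$.
\end{lemma}

\begin{proof}
Theorem \ref{thm_local}(1) gives $\sum_\alpha u/(x_\alpha^2+u^2)\prec1$ for $N^\varepsilon\le u\le N$. Hence, for fixed $\zeta\notin\R$,
\begin{equation}\label{apriori}
\sum_\alpha(1+|x_\alpha|)^{-2}\prec1,\qquad\sum_{|x_\alpha|>n_*}x_\alpha^{-2}\prec n_*^{-1},\qquad\max_{a,b}\|G_{ab}(\zeta/N)\|\prec1 .
\end{equation}
For the last bound, compare $\zeta$ with $\ii u=\ii N^\varepsilon$ in the spectral decomposition, using $|(x-\zeta)^{-1}-(x-\ii u)^{-1}|\le Cu^2/(x^2+u^2)$.

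\emph{Step 1: overlaps.} Define the graded matrix $\gamma(\psi,\psi')=\sum_ac_{t(a)}^{-1}\psi(a)\psi'(a)^*$, so that $\av{B_0\gamma(\psi,\psi')}=\psi'^*B_0\psi$. For Hermitian graded $B_0$, Theorem \ref{thm_local}(3) applies to $B_0-\av{B_0\Gamma}/\nu$. Thus for any orthonormal eigenbasis $(\psi'_\mu)$ of $H$,
\begin{equation}\label{eth}
\E\sum_{|x_\alpha|,|x'_\mu|\le n_*}\big\|\gamma(\psi_\alpha,\psi'_\mu)-(\psi_\mu'^*\psi_\alpha)\Gamma/\nu\big\|^2\prec n_*^{-1/4}.
\end{equation}
By (F1) and Theorem \ref{thm_local}(4), the same bound holds without the subtracted term for an eigenbasis of $L_l(E)(X)$ or of its conjugate, $l\ne j$. If $\theta=0$, it also holds without that term for an eigenbasis of $\overline H$.

In all these cases, Bessel's inequality shows that the row and column sums of $\|\gamma(\psi_\alpha,\psi'_\mu)\|^2$ are bounded. Consider a sum over $\alpha,\mu$ of a bilinear expression in two such overlaps, with weights $O_\prec((1+|x_\alpha|)^{-1}(1+|x'_\mu|)^{-1})$. By the Schur test and \eqref{apriori}, the terms with $|x_\alpha|>n_*$ or $|x_\mu'|>n_*$ contribute $O_\prec(n_*^{-1/2})$. For the remaining terms we use \eqref{eth} and the Cauchy--Schwarz inequality. In such a sum we may therefore replace each overlap by its approximation, at a cost $O_\prec(n_*^{-1/8})$ in $L^1$.

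\emph{Step 2: one resolvent.} For $g=g(\zeta/N)$, we have
\[
g-\av g\,\Gamma/\nu=\sum_\alpha\frac{\gamma(\psi_\alpha,\psi_\alpha)-\Gamma/\nu}{x_\alpha-\zeta}.
\]
Subtract the same identity at $\ii\sqrt{n_*}$, where $g=M+O_\prec(n_*^{-1/4})$. By \eqref{apriori} and \eqref{eth}, we get $g=\re M+s_N(\zeta)\Gamma+O_\prec(n_*^{-1/8})$ in $L^2$.

The function $\av{1-K_0g+S[g]g}$, evaluated at $g=\re M+s\Gamma$, is quadratic in $s$. It vanishes at $s=\pm\ii$, and its leading coefficient is $\kappa=\av{S[\Gamma]\Gamma}>0$. Hence, in $L^1$,
\begin{equation}\label{quadratic}
\av{1-K_0g+S[g]g}=\kappa\,(s_N(\zeta)^2+1)+O_\prec(n_*^{-1/8}).
\end{equation}

\emph{Step 3: integration by parts.} Let $F$ include the factors with $l\ne j$. The function $\Theta$ is continuous in $X$, and $\Theta^\nu$ is a constant multiple of $\det(H-\ii/N)/\det(H+\ii/N)$. So $\Theta$ is smooth, and by \eqref{apriori}, Lemma \ref{lem_ibp} applies to $FG(\zeta/N)$ with $\Xi=1$. Using $(H-\zeta/N)G=1$, we obtain
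\begin{equation}\label{SD}
\E\,F\Big(\av{1-K_0g}+\frac1N\wt\E\tr\wt WG\wt WG\Big)=\frac1N\E\wt\E\,\tr(\wt WG)\,\wt\partial F+O_\prec(N^{-1/2}).
\end{equation}
We expand in eigenvectors. For any vectors $v_1,\dots,v_4$, the covariance of $\wt X$ gives
\begin{equation}\label{cov}
N\wt\E(v_1^*\wt Wv_2)(v_3^*\wt W'v_4)=\av{S_{LL'}[\gamma(v_2,v_3)]\gamma(v_4,v_1)}+\av{S_{L\overline{L'}}[\gamma(v_2,\overline v_4)]\gamma(\overline v_3,v_1)} .
\end{equation}
If $L'=L$ and $\theta\ne0$, the last term equals $\av{S[\gamma(v_2,\mathcal Tv_4)]\gamma(\mathcal Tv_3,v_1)}$. Put $t_{\alpha\mu}=|\psi_\alpha^*\mathcal T\psi_\mu|^2$ if $\theta\ne0$, and $t_{\alpha\mu}=0$ otherwise. This matrix is symmetric, has row sums $|\theta|$, and vanishes unless $x_\alpha=x_\mu$.

On the left side of \eqref{SD}, we use \eqref{cov} with the vectors $\psi_\alpha,\psi_\mu,\psi_\mu,\psi_\alpha$. The first term sums exactly to $\av{S[g]g}$. By Step 1 and $\mathcal T^2=\theta$, the second may be replaced by
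\[
\frac{\kappa\theta}{\nu^2}\sum_{\alpha,\mu}\frac{t_{\alpha\mu}}{(x_\alpha-\zeta)(x_\mu-\zeta)}=\frac{\kappa\theta}\nu s_N'(\zeta).
\]

On the right side, the variation of $H$ contributes $N\sum_\mu f(x_\mu)\psi_\mu^*\wt W\psi_\mu$ to $\wt\partial F$. Here $|f(x)|\prec(1+|x|)^{-1}$ and $\sum_\mu f(x_\mu)/(x_\mu-\zeta)=-\nabla_\zeta F$. We use \eqref{cov} with the vectors $\psi_\alpha,\psi_\alpha,\psi_\mu,\psi_\mu$. By Step 1, this contribution may be replaced by
\[
\frac\kappa{\nu^2}\sum_{\alpha,\mu}\frac{f(x_\mu)(\delta_{\alpha\mu}+t_{\alpha\mu})}{x_\alpha-\zeta}=-\frac{\kappa(1+|\theta|)}{\nu^2}\nabla_\zeta F .
\]
The variations of $L_l(E)(X)$, $l\ne j$, give sums of the same kind in which the overlaps are approximated by zero. Combining these estimates with \eqref{quadratic} and \eqref{constants}, and dividing by $\kappa$, proves the lemma.
\end{proof}

\subsection{Convergence of the eigenvalues at a fixed parameter}

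We first bound moments, by the argument of \cite{BMP}. Let $y=\im\zeta>0$ and $P=s_N(\zeta)^2+1$. We have $|s_N'(\zeta)|\le|s_N(\zeta)|/y$, and $|\nabla_\zeta s_N(w)|\le|s_N(\zeta)|/y^2$ for $w=\zeta,\overline\zeta$. Lemma \ref{lem_loop} with $F=P^{p-1}\overline P^p$ gives
\[
\E|P|^{2p}\le Cy^{-1}\E|P|^{2p-1}|s_N|+Cp\,y^{-2}\E|P|^{2p-2}|s_N|^2+o(1).
\]
Since $|s_N|^2\le1+|P|$, H\"older's inequality yields $\limsup\|P\|_{2p}\le C(\sqrt p/y+p/y^2)$. Also $|s_N-\ii|\le\min(|P|,|P|^{1/2})$, because $\im s_N\ge0$. Hence $\limsup\|s_N(\zeta)-\ii\|_p\le C\sqrt p/y$.

So the Nevanlinna functions $(s_N^{(j)})_{j\le r}$ are tight. Let $(s^{(j)})$ be a subsequential limit in distribution. Convergence of Nevanlinna functions implies vague convergence of their measures. For counting measures, it also implies locally uniform convergence in $\C$ away from the limiting points, so $\Theta$ converges as well. By uniform integrability, each $s^{(j)}$ satisfies \eqref{loop} and \eqref{subg}.

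Moreover, \eqref{loop} for $s^{(j)}$ holds with any polynomial in the values of the other $s^{(l)}$ as an extra factor. By \eqref{subg}, these polynomials are dense in $L^2$ of the $\sigma$-field that they generate. Hence \eqref{loop} holds conditionally on each event of positive probability in that $\sigma$-field, and so does \eqref{subg}, with a larger constant. By Proposition \ref{prop_uniq}, the $s^{(j)}$ are independent, and the law of $s^{(j)}$ depends only on $\beta_j$.

To identify it, take Gaussian matrices with $\sigma_1=1$ and $\sigma_2=\sigma_3=\sigma_4=-1$. Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices. The GOE, GUE and GSE are
\[
X_1,\qquad\frac{X_1+X_2}{\sqrt2},\qquad\frac12\Big(I_2\otimes X_1+\sum_{l=1}^3\tau_l\otimes X_{l+1}\Big).
\]
With $M=\ii$, these pencils are simple, and they are stable because $S$ is a projection. The first and third are congruent to their conjugates, by $O=1$ and $O=\tau_2$. The second has $S_{L\overline L}=0$. So all three are regular, with indices $1,2,4$, and the above argument applies to them. We conclude that the processes $\sum_\alpha\delta_{x_\alpha}$ of the matrices $L_j(E)(X)$ converge jointly to $\nu_j$ times independent $\Sine_{\beta_j}(1/\pi)$ processes.

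\subsection{From eigenvalues to zeros}

Let $v=\ell(\partial_zL_j(E))/\nu$ and $B=\partial_zL_j(E)-v$. Since $\ell(1)=\nu$, we have $\ell(B)=0$. Uniformly for bounded $\zeta$,
\begin{equation}\label{homotopy}
NL_j(E+\zeta/N)(X)=(NH+v\zeta)+\big(\zeta B(X)+O_\prec(N^{-1})\big),
\end{equation}
where the error is in operator norm. Fix $\delta>0$, and suppose that $\min_\alpha|x_\alpha+v\zeta|\ge\delta$. With $U=|NH+v\zeta|^{-1/2}$, we have
\[
\|UB(X)U\|\le\delta^{-1}\|\Pi B(X)\Pi\|+O_\prec(n_*^{-1/2}).
\]
The right side does not depend on $\zeta$, and tends to zero in probability by Theorem \ref{thm_local}(3). So with probability $1-o(1)$, the matrix \eqref{homotopy} is invertible at all such $\zeta$ in a given bounded set. It stays invertible when the second bracket is multiplied by any number in $[0,1]$.

Suppose $v\ne0$. In the bounded set, all zeros then lie in the discs of radius $\delta/|v|$ about the points $-x_\alpha/v$. By the argument principle, each component of the union of these discs that lies inside the set contains as many zeros as centers. The number of centers in a bounded set is tight, and $\delta$ is arbitrary. Hence the zeros have the same joint limit as the points $-x_\alpha/v$. As the sine processes are invariant under reflection, this is the claimed limit.

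If $v=0$, there are no zeros in the bounded set unless $\min_\alpha|x_\alpha|<\delta$. The limiting probability of this event tends to zero with $\delta$. This proves Theorem \ref{thm_simple}. \qed

\section{Proof of Theorem \ref{thm_local}}\label{sec_local}

\subsection{One resolvent}

\begin{proof}[Proof of (1)]
Let $z=\ii\eta$, and let $M(z)$ be given by Lemma \ref{lem_free} with $J=1$. Since $M$ is stable and attained, $M(z)=M+O(\eta)$. Together with Lemma \ref{lem_free}(iii) and $\|M(z)\|\le1/\eta$, this shows that $M(z)$ and $(1-M(z)S[\cdot]M(z))^{-1}$ are bounded uniformly in $\eta>0$.

Put $\Delta=g-M(z)$ and $\Psi=(N\eta)^{-1/2}$. Superscripts denote the removal of block rows and columns. Schur's formula gives
\begin{align*}
G_{aa}^{-1}&=H_{aa}-z-\sum_{b,c\ne a}W_{ab}G^{(a)}_{bc}W_{ca},\\
G_{ab}&=-G_{aa}\Big(W_{ab}-\sum_{c,c'\ne a,b}W_{ac}G^{(ab)}_{cc'}W_{c'b}\Big)G^{(a)}_{bb}\qquad(a\ne b).
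\end{align*}
Removing one or two indices changes $G$ by a matrix of bounded rank and norm at most $2/\eta$, and so changes $g$ by $O(\Psi^2)$. Also, $\|G\|_F^2=\eta^{-1}\im\tr G$, and likewise for the minors.

Work on the event $\|\Delta\|\le c_0$, where $c_0$ is a small constant. By the standard large deviation bounds for quadratic forms \cite{EKYY}, the two sums are within $O_\prec(\Psi)$ of their conditional expectations. Hence
\[
G_{aa}=P_{t(a)}\big(M(z)^{-1}-S[\Delta]\big)^{-1}+O_\prec(\Psi),\qquad G_{ab}=O_\prec(\Psi).
\]
Averaging over $a$ gives $\Delta-M(z)S[\Delta]M(z)=O(\|\Delta\|^2)+O_\prec(\Psi)$. Thus $\|\Delta\|\prec\Psi$ on this event.

The event holds surely when $\eta$ is a large constant. Since $\Delta$ is $CN^2$-Lipschitz in $\eta$, we can decrease $\eta$ in steps of size $N^{-3}$ down to $N^{-1+\varepsilon}$, and take a union bound.
\end{proof}

\begin{proof}[Proof of (2)]
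Take $z=\ii\eta_*$ and put $\omega=\|\Gamma\|+n_*^{-1/2}$. By (1), $\|G\|_F^2\prec N\omega/\eta_*$. Let
\[
D=\ul{WG}+S[g]g=\ul1+(z-K_0+S[g])g,\qquad\ul1=1+O(N^{-1/2}).
\]
Then $M(z)D=-\Delta+M(z)S[\Delta]M(z)+O(\|\Delta\|^2+N^{-1/2})$, so $\|\Delta\|\prec\|D\|+N^{-1/2}$.

Apply Lemma \ref{lem_ibp}, with $\Xi=1$, to $G$ times an entry of $D^*$. When the derivative acts on $G$, the main term of \eqref{contract} cancels $S[g]g$, and the error term is $O_\prec(\omega/n_*)$. The entries of the derivative of $g^*$ in $x_{ab}$ are linear combinations of entries of $N^{-1}(G^*B_0G^*)_{ab}$ and $N^{-1}(G^*B_0G^*)_{ba}$, with $B_0$ fixed and graded. So the derivative of $D^*$ contributes $O_\prec(N^{-3}\|G\|\|G\|_F^2)=O_\prec(\omega/n_*^2)$. Therefore
\[
\E\|D\|^2\prec\frac\omega{n_*}\E\|D\|+\frac\omega{n_*^2}+N^{-1/2}.
\]
Since $N^{-1/2}=n_*^{-4}$, this proves (2).
\end{proof}

\subsection{Two resolvents}

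\begin{proof}[Proof of (3) and (4)]
In (3), set $L'=L$ and $\mathbf B=B(X)$. In (4), set $\mathbf B=B_0$. Write $\eta=\eta_*$, $G=G(\pm\ii\eta)$ and $G'=G'(\pm\ii\eta)$, where the two signs are arbitrary and the prime refers to $L'$. Let $M_1\in\{M,M^*\}$ and $M_2\in\{M',M'^*\}$ be the corresponding limits. Define
\[
U=G\mathbf BG',\qquad T=\ul U,\qquad\phi=\eta^2\|U\|_F .
\]
The quantity $\phi$ does not depend on the signs, and
\begin{equation}\label{phi}
\tfrac14\|\Pi\mathbf B\Pi'\|_F^2\le\phi^2=n_*\eta\cdot N^{-1}\tr\big(\mathbf B^*\,\im G\;\mathbf B\,\im G'\big).
\end{equation}

We first bound $T$ in terms of $\phi$. Let $\Pi_1$ be the spectral projection of $H$ onto $[-\sqrt{n_*}\eta,\sqrt{n_*}\eta]$. By (1),
\[
\operatorname{rank}\Pi_1\prec n_*^{3/2},\qquad\|(1-\Pi_1)G\|_F^2\prec\frac N{\sqrt{n_*}\,\eta},\qquad\|G\|_F^2+\|G'\|_F^2\prec\frac N\eta .
\]
Estimating $\Pi_1U$ and $(1-\Pi_1)U$ in trace norm gives
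\begin{equation}\label{Tbound}
\eta\|T\|\prec n_*^{-1/4}(1+\phi).
\end{equation}

The entries of $G$ and $G'$ are $O_\prec(1)$, and $\|\mathbf B\|\prec1$. So Lemma \ref{lem_ibp} applies to $U$ with $\Xi=N$. We have
\[
\wt\partial U=-G\wt WU-U\wt W'G'+G(\wt\partial\mathbf B)G',
\]
and by \eqref{contract} the last term contributes $O_\prec(1)$. Integrate by parts in $(H\mp\ii\eta)U=\mathbf BG'$, noting that $\ul{\mathbf BG'}=O_\prec(N^{1/2})$. Then replace $g$ and $g'$ by $M_1$ and $M_2$. This gives
\begin{equation}\label{eqT}
\E T-M_1S_{LL'}[\E T]M_2=O_\prec(\Upsilon),
\end{equation}
where
\[
\Upsilon=\E\big[(\|g-M_1\|+\|g'-M_2\|+\eta)\|T\|\big]+N^{-3/2}\eta^{-5/2}\,\E\phi+N^{1/2}.
\]
Integrating by parts in the random part of $\mathbf B^*$ in the same way, we get
\begin{equation}\label{eqB}
N^{-1}\E\tr\mathbf B^*U=\mathfrak l(\E T)+O_\prec(\Upsilon),\qquad\mathfrak l(R)=\av{B_0^*R}-\av{S_{BL}[M_1]R}-\av{S_{BL}[R]M_2}.
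\end{equation}
The last two terms of $\mathfrak l$ are absent in case (4).

We claim that $\mathfrak l$ vanishes on the kernel of $1-M_1S_{LL'}[\cdot]M_2$. For equal signs, the kernel is zero by stability and (F1). For opposite signs, we use Lemma \ref{lem_struct}(iii), (F1) and \eqref{ward}. In case (4) the kernel is again zero. In case (3) it is $\C\Gamma$, and
\[
\mathfrak l(\Gamma)=\frac{\mathfrak a_M(B)-\mathfrak a_{M^*}(B)}{2\ii}=\ell(B)=0 .
\]
These linear maps do not depend on $N$. So \eqref{eqT} and \eqref{eqB} give $N^{-1}\E\tr\mathbf B^*U=O_\prec(\Upsilon)$ for all four choices of signs. By \eqref{phi}, \eqref{Tbound}, part (2) and the Cauchy--Schwarz inequality,
\[
\|\phi\|_2^2\prec n_*\eta\Upsilon\prec n_*^{-1/4}(1+\|\phi\|_2)+n_*^{-1/2}\|\phi\|_2+n_*^2N^{-1/2}.
\]
Hence $\E\phi^2\prec n_*^{-1/4}$, which proves (3) and (4).
\end{proof}

\section{Proof of Proposition \ref{prop_uniq}}\label{sec_uniq}

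The characterization is due to \cite{BH}. We claim no novelty for it, or for the equations of Calogero--Moser type for ratios of characteristic polynomials that we use below.

\emph{Step 1: ratios.} We attach charges $q_a\in\{1,-\beta/2\}$ to variables $z_a$. A \emph{cluster} is a set of variables with charges $(1,-\frac12,-\frac12)$, $(1,-1)$ or $(1,1,-2)$, for $\beta=1,2,4$ respectively. Take finitely many clusters, and assign an open half-plane $\C_\pm$ to each. The variables of negative charge range over the assigned half-planes, and those of positive charge over $\C$. Put
\[
\Xi(z)=\prod_a\chi(z_a)^{q_a},\qquad Z(z)=\E\,\Xi(z),
\]
using one branch of $\log\chi$ in each half-plane. The total charge is zero and the charge in each half-plane is an integer, so $\Xi$ is well defined. For nonreal $z_a$,
\[
\Xi=\Theta^Q\exp\Big(-\sum_aq_a\int_{\pm\ii}^{z_a}s\Big),
\]
where $Q$ is the charge in $\C_+$ and each path stays in one half-plane. By \eqref{subg}, all moments of $\Xi$ are locally bounded. This remains true near real $z_a$ of positive charge, because $|\chi(x+\ii y)|$ is nondecreasing in $|y|$. So $Z$ is analytic.

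Differentiating in one positive variable of each cluster, and then merging the variables of each cluster, gives all the mixed moments of $s$. By \eqref{subg}, these determine its law. It therefore suffices to show that $Z$ is unique.

\emph{Step 2: a linear system.} By Riemann sums, the exponential series and \eqref{subg}, equation \eqref{loop} holds for $F=\Xi$, with $\nabla_\zeta\Xi=-\Xi\sum_bq_bs[\zeta,z_b]$. Put $D_a=-q_a^{-1}\partial_{z_a}$. Then
\[
D_a\Xi=s(z_a)\Xi,\qquad D_a^2\Xi=\big(s(z_a)^2-s'(z_a)/q_a\big)\Xi .
\]
Both charges satisfy $2/\beta-1-2q_a/\beta=-1/q_a$. So $\zeta=z_a$ in \eqref{loop} gives
\begin{equation}\label{CMS}
(D_a^2+1)Z=\frac2\beta\sum_{b\ne a}q_b\frac{(D_a-D_b)Z}{z_a-z_b}.
\end{equation}
For a vector of signs $\tau$, let $Z_\tau=\prod_a\frac{1-\ii\tau_aD_a}2Z$. By induction on the order, \eqref{CMS} expresses every derivative of $Z$ as a linear combination of the $Z_\tau$, with coefficients polynomial in the $(z_a-z_b)^{-1}$. Using $(D_a-\ii\tau_a)(1-\ii\tau_aD_a)=-\ii\tau_a(D_a^2+1)$, we find
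\begin{equation}\label{system}
\partial_{z_a}Z_\tau=-\ii\tau_aq_aZ_\tau-\frac{\tau_aq_a}\beta\sum_{b\ne a}\frac{q_b}{z_a-z_b}\sum_{\tau'}(\tau'_a-\tau_b)Z_{\tau'}+\cdots .
\end{equation}
Here $\tau'$ agrees with $\tau$ outside the coordinate $a$. The coefficients of the omitted terms contain only monomials of degree at least two in the inverse differences.

Let $y=(y_\tau)$ be the difference of the vectors $(Z_\tau)$ of two solutions, and suppose $y\not\equiv0$. It solves \eqref{system}, so it has no zero on the connected set where the $z_a$ are distinct. Number the variables $a=1,2,\dots$, and let $\Omega$ be the convex set of admissible $\zeta$ with $|\re\zeta_a-a|<1/3$. For $\zeta\in\Omega$, put
\[
\Lambda_\tau(\zeta)=-\ii\sum_a\tau_aq_a\zeta_a,\qquad Q_\tau=\sum_{a:\,\tau_a=1}q_a .
\]
Along the ray $z=\mathsf r\zeta$, equation \eqref{system} reads
\[
\frac{dy}{d\mathsf r}=\big(\diag(\Lambda_\tau)+B/\mathsf r+O(\mathsf r^{-2})\big)y,\qquad B_{\tau\tau}=-\frac1\beta\sum_{a<b}q_aq_b(1-\tau_a\tau_b)=\frac2\beta Q_\tau^2 .
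\]
Call $\zeta$ generic if the numbers $\re\Lambda_\tau=\sum_a\tau_aq_a\im\zeta_a$ are distinct. In that case, Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} gives a basis of solutions of the form $e^{\mathsf r\Lambda_\tau}\mathsf r^{B_{\tau\tau}}(e_\tau+o(1))$ as $\mathsf r\to\infty$. Hence, for some $\tau=\tau(\zeta)$,
\begin{equation}\label{growth}
\|y(\mathsf r\zeta)\|\asymp e^{\mathsf r\re\Lambda_\tau}\,\mathsf r^{2Q_\tau^2/\beta}.
\end{equation}

\emph{Step 3: an upper bound.} Let $\zeta$ be generic, and let $\omega_a$ be the sign of $\im\zeta_a$. For $w\in\C_\pm$, put $u(w)=\mathsf r(s(\mathsf rw)\mp\ii)$. By \eqref{subg}, $u$ is sub-Gaussian, uniformly in $\mathsf r$ and locally uniformly in $w$. We have
\[
\Xi(\mathsf r\zeta)=\Big(\frac{\chi(\ii\mathsf r)}{\chi(-\ii\mathsf r)}\Big)^{Q_\omega}e^{\mathsf r\Lambda_\omega(\zeta)}\exp\Big(-\sum_aq_a\int_{\omega_a\ii}^{\zeta_a}u\Big),
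\]
and the first factor has modulus one. Also $Z_\tau=\E\big[\Xi\prod_a(1-\ii\tau_as(z_a))/2\big]$. Thus $\|y(\mathsf r\zeta)\|=O(e^{\mathsf r\re\Lambda_\omega})$.

Next, multiply \eqref{loop} by $\mathsf r$. As $\mathsf r\to\infty$, we get
\[
\E\,u(w)\prod_lu(w_l)=-\frac2\beta\sum_{l:\ \im w\,\im w_l<0}\frac1{(w-w_l)^2}\,\E\prod_{l'\ne l}u(w_{l'})+O(\mathsf r^{-1}).
\]
So the moments of $u$ have limits that depend only on $\beta$. If $Q_\omega=0$, the same is therefore true of $e^{-\mathsf r\Lambda_\omega}Z_\tau(\mathsf r\zeta)$, and $\|y(\mathsf r\zeta)\|=o(e^{\mathsf r\re\Lambda_\omega})$. Whether or not $Q_\omega=0$, comparison with \eqref{growth} yields
\begin{equation}\label{strict}
\re\Lambda_{\tau(\zeta)}(\zeta)<\re\Lambda_\omega(\zeta).
\end{equation}

\emph{Step 4: convexity.} The functions $\mathsf r^{-1}\log\|y(\mathsf r\zeta)\|$ are plurisubharmonic on $\Omega$, and uniformly Lipschitz by \eqref{system}. By \eqref{growth}, they converge locally uniformly to a continuous plurisubharmonic function $h$, with $h(\zeta)=\re\Lambda_{\tau(\zeta)}(\zeta)$ at generic points. By continuity, $\tau(\zeta)$ is constant on each component of the generic set. So $h$ depends only on $\im\zeta$, and is therefore convex.

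Let $\tau$ be the value of $\tau(\zeta)$ on one component. Convexity gives $h\ge\re\Lambda_\tau$ on all of $\Omega$. Choose a generic $\zeta$ with $\omega_a=\tau_a$ for every positive charge. For a negative charge, $\tau_aq_a\im\zeta_a\ge\omega_aq_a\im\zeta_a$. Hence
\[
h(\zeta)\ge\re\Lambda_\tau(\zeta)\ge\re\Lambda_\omega(\zeta),
\]
which contradicts \eqref{strict}. Thus $y\equiv0$, and $Z=\sum_\tau Z_\tau$ is unique. \qed

\end{document}
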